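\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=27truemm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\ord}{ord}

\title[Powers of algebraic numbers modulo one]{Powers of algebraic numbers modulo one and\\ a quantitative Ridout theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sequence $(3/2)^n$ is conjectured to be uniformly distributed modulo $1$, but the known lower bounds for the number of its first $N$ terms outside a short arc are logarithmic. We prove that at least $N^{1/6-o(1)}$ of them lie outside any given arc of length less than $1/3$. A power bound holds for every sequence $\xi\theta^n$ with $\xi\ne0$ and $\theta>1$ real algebraic, apart from the usual Pisot and Salem exceptions. We also find the order of magnitude of the logarithmic measure of the exceptional set in Mahler's theorem:
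\[
\sum_{n\ge1,\ \|(3/2)^n\|<e^{-\ep n}}\frac1n\asymp\log\frac1\ep\qquad(\ep\to0).
\]
Finally, for infinitely many $N$, an algebraic irrational number of degree $d$ has at least $N^{c(\log d)/d}$ digit changes among its first $N$ digits, where $c>0$ is absolute.
\end{abstract}

\maketitle

\section{Introduction}

Let $\xi\neq0$ and $\theta>1$ be real algebraic numbers. For an arc $I\subset\R/\Z$ of length $|I|$, put
\[
E(N;I)=\#\{1\le n\le N\colon \xi\theta^n \bmod 1\notin I\}.
\]
If $(\xi\theta^n)$ is uniformly distributed modulo $1$, then $E(N;I)/N\to1-|I|$. Uniform distribution is expected in two classical cases. The first is that of an integer $\theta=b$ and an irrational $\xi$, where it is Borel's conjecture \cite{Borel} that $\xi$ is normal to base $b$. The second is that of $\xi=1$ and a non-integral rational $\theta$. In both cases, Kanado and Saito \cite{KS} showed that it is equivalent to the vanishing of certain means of the Riemann zeta function along vertical arithmetic progressions.

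Much less is known unconditionally. Let $A\in\Z[X]$ be the minimal polynomial of $\theta$, and let $|\cdot|_1$ be the sum of the absolute values of the coefficients of a polynomial. The \textit{reduced length} of $\theta$ is $\ell(\theta)=\inf_Q|AQ|_1$, where $Q\in\R[X]$ has leading or constant coefficient $1$. For example, $\ell(p/q)=p$ for coprime $p>q\ge1$. By the work of Flatto, Lagarias, and Pollington \cite{FLP} and Dubickas \cite{Dubickas}, we have $E(N;I)\to\infty$ whenever $|I|<1/\ell(\theta)$, unless $\theta$ is a Pisot or Salem number and $\xi\in\Q(\theta)$.

Gao and Yip \cite{GY} gave lower bounds of order $\log N$ for counting functions of this kind. The quantitative Subspace Theorem led Bugeaud and Evertse \cite{BE} and Kaneko \cite{Kaneko} to bounds of order $(\log N)^{3/2}(\log\log N)^{-1/2}$ when $\theta$ is an integer or an algebraic integer. The published power bounds come from the method of Bailey, Borwein, Crandall, and Pomerance \cite{BBCP}, who found $\gg N^{1/d}$ non-zero digits among the first $N$ binary digits of an algebraic number of degree $d\ge2$. That method needs a base of Pisot or Salem type, together with positivity of the digits or a divisibility condition (see \cite{KK}). To our knowledge, no power bound was known for $(3/2)^n$. Our first result gives one for all algebraic pairs $(\xi,\theta)$ covered by Dubickas's theorem.

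\begin{theorem}\label{T1}
Let $\xi\ne0$ and $\theta>1$ be real algebraic numbers, and put $d=[\Q(\theta,\xi):\Q(\theta)]$. If $\theta$ is a Pisot or Salem number, assume that $d\ge2$. Then, for every arc $I$ with $|I|<1/\ell(\theta)$, every $\eta>0$, and all sufficiently large $N$,
\[
E(N;I)\ge N^{1/(2d+4)-\eta}.
\]
\end{theorem}

Mahler \cite{Mahler} deduced from Ridout's theorem \cite{Ridout} that $\|(3/2)^n\|<e^{-\ep n}$ has finitely many solutions for each $\ep>0$. The interval theorem of Evertse and Ferretti \cite{EF} bounds the sum of their reciprocals by $O(\ep^{-2}\log^2(1/\ep))$. See Stephan \cite{Stephan} for a recent extension of that theorem and a discussion of the factor $\ep^{-2}$. We remove the power of $\ep$ altogether.

\begin{theorem}\label{T2}
Let $p>q\ge1$ be coprime integers, and let $\xi\neq0$ be a real algebraic number of degree $d$, with $d\ge2$ if $q=1$. As $\ep\to0$, we have
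\[
\log\frac1\ep-O(1)\le\sum_{\substack{n\ge1\\ \|\xi(p/q)^n\|<e^{-\ep n}}}\frac1n\le(2d+4+o(1))\log\frac1\ep.
\]
\end{theorem}

Taking $\ep=N^{-\delta}$, we see that the set of $n$ with $\|\xi(p/q)^n\|<\exp(-n^{1-\delta})$ has upper logarithmic density at most $(2d+4)\delta$.

Our third result concerns digits. Let $\alpha$ be a real algebraic number of degree $d\ge2$, let $\{\alpha\}=\sum_{i\ge1}c_ib^{-i}$ be the expansion of its fractional part in an integer base $b\ge2$, and put $B(N)=\#\{1\le i\le N\colon c_i\ne c_{i+1}\}$.

\begin{theorem}\label{T3}
If $B(N)\ll N^{1/t}$ for some $t>0$, then
\begin{equation}\label{eq:T3}
\sum_{j=1}^{d-1}\max\left(0,\frac tj-4\right)\le2(d-1).
\end{equation}
Consequently, with $o(1)$ depending only on $d$,
\[
\limsup_{N\to\infty}\frac{\log B(N)}{\log N}\ge\left(\frac12-o(1)\right)\frac{\log d}{d}\qquad\text{as }d\to\infty.
\]
\end{theorem}

There are at least $B(N)/2-1$ non-zero digits among the first $N$. Thus, for infinitely many $N$, the exponent $1/d$ of \cite{BBCP} is improved by a factor of order $\log d$. The first ten terms of \eqref{eq:T3} already give an improvement for every $d\ge41$. It also follows that $\sum_n b^{-n^k}$ is not algebraic of degree less than $(1/2-o(1))k\log k$ as $k\to\infty$. We stress that these results do not give a positive proportion, so they remain far from normality.

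For the means of \cite{KS}, we obtain a saving over the trivial bound.

\begin{corollary}
Let $\xi>0$ and $\theta$ be as in Theorem~\ref{T1}. For every $\eta>0$ and all sufficiently large $N$,
\[
\sum_{1\le|n|\le N}\zeta\left(-1+\frac{2\pi in}{\log\theta}\right)\frac{e^{2\pi in\log\xi/\log\theta}}{n^2}\le\frac{\pi^2\log N}{3\log^2\theta}-(\log N)^{1/(2d+4)-\eta}.
\]
\end{corollary}

\begin{proof}
The sum is real. By \cite[Theorem~2.2]{KS} with $k=1$, it equals
\[
\frac{2\pi^2}{\log\theta}\sum_{0<n<\log N/\log\theta}\left(\frac16-\{\xi\theta^n\}(1-\{\xi\theta^n\})\right)+O(\log\log N).
\]
Apply Theorem~\ref{T1} to a short arc centered at $0$.
\end{proof}

\begin{notation}
We write $\{y\}$ for the fractional part of $y$ and $\|y\|$ for its distance from $\Z$. For a place $v$ of a number field $F$, the absolute value $|\cdot|_v$ extends the usual or a $p$-adic absolute value of $\Q$, and $d_v=[F_v:\Q_v]/[F:\Q]$. The product formula reads $\sum_vd_v\log|y|_v=0$ for $y\in F^\times$. For a non-zero vector $\mathbf y$, we put $|\mathbf y|_v=\max_i|y_i|_v$ and $h(\mathbf y)=\sum_vd_v\log|\mathbf y|_v\ge0$. Polynomials, and linear functionals on spaces of polynomials, are regarded as vectors through the monomial basis.
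\end{notation}

\section{A general result and proofs of Theorems~\ref{T1}--\ref{T3}}

Fix a number field $F$, a finite set of places $S=S_+\sqcup S_-$ containing the archimedean ones, a constant $C\ge1$, an integer $J\ge1$, and points
\[
\alpha_v=(\alpha_{v,1},\dots,\alpha_{v,J})\in F^J\qquad(v\in S_+).
\]
Let $\Gamma$ be the additive group generated by the differences $\alpha_v-\alpha_{v'}$, and let $r$ be its rank. \textit{We assume that $\Gamma$ spans $F^J$ over $F$.} For $J=1$, this only means that the $\alpha_v$ are not all equal.

Given $\ep>0$, consider real numbers $e_v\ge1/C$ $(v\in S_+)$ and $e_v\ge0$ $(v\in S_-)$ with
\begin{equation}\label{eq:ev}
\sum_{v\in S_+}d_ve_v=1+\ep,\qquad\sum_{v\in S_-}d_ve_v=1.
\end{equation}
We call $x\in F$ a \textit{solution of type $j$ and level $w>0$} if $|x|_v\le1$ for $v\notin S$ and
\begin{equation}\label{eq:sol}
|x-\alpha_{v,j}|_v\le Ce^{-e_vw}\quad(v\in S_+),\qquad|x|_v\le Ce^{e_vw}\quad(v\in S_-).
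\end{equation}
A set of positive numbers is \textit{$\ep$-spaced} if $w'\ge(1+\ep)w$ for any two of its elements $w<w'$. Throughout, $\Lambda=\ep^{-1}\log(1/\ep)$.

\begin{theorem}\label{main}
For every $\eta>0$, there is $\ep_0>0$, depending only on $F,S,C,(\alpha_v)$, and $\eta$, with the following property. Let $0<\ep<\ep_0$, and let $(e_v)$ be as above. Let $W_1\supset\dots\supset W_J$ be finite $\ep$-spaced subsets of $[\ep^{-4-\eta},\infty)$ such that each $w\in W_j$ is the level of a solution of type $j$. Then
\[
\#W_1+\dots+\#W_J\le(2r+\eta)\Lambda.
\]
\end{theorem}

The proof occupies Sections~\ref{S4}--\ref{S7}. To deduce Theorem~\ref{T1}, we convert a long stay in $I$ into a solution. The periodicity argument below is that of Dubickas \cite{Dubickas}.

\begin{lemma}\label{run}
Let $|I|<1/\ell(\theta)$. There is an integer $c\ge1$ such that, if $\xi\theta^n\bmod1\in I$ for all integers $n\in[n_0,n_1]$, then some $x\in\Q(\theta)$ has the following properties for all integers $n\in[n_0+c,n_1-c]$. The number $cx\theta^n$ is an algebraic integer, $|(x-\xi)\theta^n|\le c$, and $|\sigma(x\theta^n)|\le c$ for every embedding $\sigma\ne\mathrm{id}$ of $\Q(\theta)$ into $\mathbb C$.
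\end{lemma}

\begin{proof}
Lift $I$ to a real interval, and write $\xi\theta^n=p_n+\delta_n$ with $p_n\in\Z$ and $\delta_n\in I$. With $A=\sum_ja_jX^j$, the integers
\[
s_n=\sum_ja_jp_{n+j}=-\sum_ja_j\delta_{n+j}
\]
are bounded. Choose $Q=\sum_{j=0}^tq_jX^j$ with $q_0=1$ or $q_t=1$ and $|AQ|_1|I|<1$. Then $|\sum_jq_j(s_{n+j}-s_{n'+j})|<1$ whenever the terms are defined. Hence $t$ consecutive terms of $(s_n)$ determine the next one if $q_t=1$, and the preceding one if $q_0=1$. After boundedly many terms are discarded at the ends, $(s_n)$ is therefore periodic, with a period $g$ that we may take to depend only on $\theta$ and $I$.

Since $A$ is coprime to $X^g-1$, there is a $g$-periodic rational sequence $(b_n)$, from a fixed finite set, with $\sum_ja_jb_{n+j}=s_n$. On the shortened range, $p_n-b_n$ satisfies the recurrence with characteristic polynomial $A$, so it equals $\operatorname{Tr}(x\theta^n)$ for some $x\in\Q(\theta)$. Let $(\omega_j)$ be the basis of $\Q(\theta)$ dual to $(\theta^j)_{0\le j<\deg A}$ for the trace form. Then
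\[
x\theta^n=\sum_j(p_{n+j}-b_{n+j})\omega_j,
\]
which has bounded denominator. The inequalities follow by applying $\sigma$ and substituting $p_{n+j}=\xi\theta^{n+j}-\delta_{n+j}$, because $\sum_j\theta^j\sigma(\omega_j)$ is $1$ for $\sigma=\mathrm{id}$ and $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1} assuming Theorem~\ref{main}]
Let $F\subset\mathbb C$ be the Galois closure of $\Q(\theta,\xi)$. For each archimedean $v$, choose an automorphism $\sigma_v$ with $|y|_v=|\sigma_vy|$ on $F$. Let $S$ consist of the archimedean places, the places dividing the integer $c$ of Lemma~\ref{run}, and those with $|\theta|_v\ne1$. Put $S_+=\{v\colon|\theta|_v>1\}$ and $J=1$. Set $\alpha_v=\sigma_v^{-1}\xi$ if $v$ is archimedean and $\sigma_v\theta=\theta$, and set $\alpha_v=0$ otherwise.

The non-zero $\alpha_v$ are exactly the $d$ conjugates of $\xi$ over $\Q(\theta)$. If $\theta$ is neither a Pisot nor a Salem number, then $\alpha_v=0$ also occurs for some $v\in S_+$. Thus $1\le r\le d$. Put $h_\theta=\sum_{v\in S_+}d_v\log|\theta|_v$ and
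\begin{equation}\label{eq:choice}
e_v=(1+\ep)\frac{\log|\theta|_v}{h_\theta}\quad(v\in S_+),\qquad e_v=-\frac{\log|\theta|_v}{h_\theta}\quad(v\in S_-).
\end{equation}
Suppose that $\ep y$ is large and that $\xi\theta^n\bmod1\in I$ for all $n\in[y,(1+\ep)y]$. Using Lemma~\ref{run} near the right endpoint for $v\in S_+$ and near the left endpoint otherwise, we get a solution of level $h_\theta y$, with $C$ independent of $\ep$ and $y$.

Define $\ep$ by $N=\ep^{-(2d+4+3\eta)}$, and let $y$ run over the powers of $1+\ep$ in $[\ep^{-4-\eta}/h_\theta,N/2]$. There are $(2d+2\eta+o(1))\Lambda$ of them. By Theorem~\ref{main}, all but $(2d+\eta)\Lambda$ of the intervals $[y,(1+\ep)y]$ contain an integer counted by $E(N;I)$. An integer lies in at most two of these intervals. Hence $E(N;I)\ge\ep^{-1}$ for large $N$, which suffices since $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2} assuming Theorem~\ref{main}]
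Every $n<(\log2)/\ep$ occurs in the sum, which gives the lower bound. For the upper bound, keep the above data with $\theta=p/q$, but take $e_v=(\log\theta+\ep)/h_\theta$ for archimedean $v$ and $e_v=|\log|\theta|_v|/h_\theta$ for finite $v$. Then \eqref{eq:ev} holds with $\ep'=\ep/h_\theta$ in place of $\ep$. If $a\in\Z$ and $|\xi\theta^n-a|<e^{-\ep n}$, then $a\theta^{-n}$ is a solution of level $h_\theta n$.

Choose an $\ep'$-spaced subset of these $n$ greedily. By Theorem~\ref{main}, those with $h_\theta n\ge(\ep')^{-4-\eta}$ are covered by at most $(2d+\eta)\log(1/\ep')/\ep'$ intervals $[n,(1+\ep')n)$. Each interval contributes at most $\ep'+1/n=(1+o(1))\ep'$ to the sum. The smaller $n$ contribute at most $(4+\eta)\log(1/\ep')+O(1)$. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3} assuming Theorem~\ref{main}]
As in \cite{BBCP}, we use the fact that small powers of a sparse series are sparse. We have $\xi:=(b-1)\{\alpha\}=c_1+\sum_{i\ge1}(c_{i+1}-c_i)b^{-i}$. Let $\mathcal A=\{0\}\cup\{i\colon c_i\ne c_{i+1}\}$. For $1\le j\le d-1$, multiplying out gives $\xi^j=\sum_{i\ge0}s_{j,i}b^{-i}$, with integers $s_{j,i}\ll(i+1)^j$ supported on the $j$-fold sumset $j\mathcal A$.

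Take $\theta=b$, with $F$, $S_\pm$, and $e_v$ as in the proof of Theorem~\ref{T1}. Take $J=d-1$ and $\alpha_{v,j}=\sigma_v^{-1}\xi^j$. By Vandermonde's determinant, $\Gamma$ spans $F^{J}$ and $r=d-1$. If $y\ge\ep^{-2}$ and $(y,(1+2\ep)y]$ misses $j\mathcal A$, then $x=\sum_{i\le y}s_{j,i}b^{-i}$ satisfies
\[
|x-\xi^j|\ll y^jb^{-(1+2\ep)y}\ll b^{-(1+\ep)y}.
\]
So $x$ is a solution of type $j$ and level $y\log b$. Let $W_j$ be the set of levels obtained in this way from the powers $y$ of $1+\ep$ in $[\ep^{-4-\eta}/\log b,\ep^{-t/j}]$. These sets are nested because $0\in\mathcal A$. The set $j\mathcal A$ has $O(\ep^{-1})$ elements below $2\ep^{-t/j}$, and each excludes $O(1)$ values of $y$. Hence $\#W_j\ge(t/j-4-\eta-o(1))\Lambda$. Theorem~\ref{main} now gives \eqref{eq:T3} on letting $\ep\to0$ and then $\eta\to0$.

The term $j=1$ shows that $t\le2d+2$. For $d\ge3$, all terms with $j\le t/4$ therefore occur in \eqref{eq:T3}, and $t\log(t/4)-t\le2d$. Thus $t\le(2+o(1))d/\log d$.
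\end{proof}

\section{Sketch of the proof of Theorem~\ref{main}}

Suppose that $J=1$ and that $x_1,\dots,x_m$ are solutions of levels $w_1,\dots,w_m$. Give the variable $X_i$ the weight $w_i$. Call $(1+\ep)\ord P-\deg P$ the \textit{slope} of a polynomial $P$, where $\ord P$ is its weighted order of vanishing on a set containing the points $(\alpha_v,\dots,\alpha_v)$. By the product formula, a polynomial whose slope is much larger than its height and its total degree vanishes at $x=(x_1,\dots,x_m)$. Roth's lemma cannot give a contradiction from this, because consecutive levels may differ only by the factor $1+\ep$.

We first show that, if $m$ is large, then there are many polynomials of positive slope on a large box $\Sigma\subset\Gamma$, embedded diagonally. In particular, $1$ is a sum of polynomials having positive slope on $\Sigma$ or on $\Sigma+x$. This step is geometric and gives no bound for the heights.

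Next, let $M(\mu)$ be the span of the polynomials of slope at least $\mu$, and let $T$ be the translation by $x$. Siegel's lemma and the product formula show that $T$ nearly preserves $M(\mu)$, outside a subspace of small codimension, if the box is shrunk slightly. Only dimensions occur in this statement, so it can be combined with polynomials of unknown height. Using the above decomposition of $1$, we find that $T$ even raises most slopes. After enough repetitions, they exceed their trivial upper bound.

Several ingredients have precedents. Adding a curve to itself is familiar from zero estimates on algebraic groups \cite{Philippon}. Nef divisors were brought into Roth's method by Esnault and Viehweg \cite{EV}. Our passage from an inequality for curves to interpolation follows Cutkosky, Ein, and Lazarsfeld \cite{CEL}; a similar passage, with widely separated weights, is used in \cite{OpenAI}. Filtrations by slope go back to Faltings and W\"ustholz \cite{FW}.

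Section~\ref{S4} selects the solutions to be used. Sections~\ref{S5} and~\ref{S6} contain the geometric and the arithmetic step, and Section~\ref{S7} combines them.

\section{Restricting the set of solutions}\label{S4}

We prove Theorem~\ref{main} by induction on $J$, so we assume it for all smaller positive values of $J$. Let $0<\eta\le1$, let $\ep$ be sufficiently small, and suppose that
\begin{equation}\label{eq:contra}
\#W_1+\dots+\#W_J>(2r+\eta)\Lambda.
\end{equation}
Implied constants, and the required smallness of $\ep$, depend only on $F,S,C,(\alpha_v)$, and $\eta$.

Multiply the points $\alpha_v$ and the solutions by a fixed positive integer, and then translate them by one of the $\alpha_v$. At the cost of enlarging $C$, we may thus assume that every $\alpha_v$ lies in $\Gamma$ and that the points of $\Gamma$ have algebraic integer coordinates. Put $\kappa=1+\ep-\ep^2$.

\begin{proposition}\label{select}
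After enlarging $C$, there are solutions $x_1,\dots,x_m$ of types $j(i)$ and integer levels $w_i\ge\ep^{-4-\eta}$ with the following properties.
\begin{enumerate}
\item[(a)] $2\Lambda\le m\le(2r+2)J\Lambda$.
\item[(b)] The intervals $[w_i,\kappa w_i)$ belonging to any one type are disjoint.
\item[(c)] Let $U\ne0$ be a subspace of $F^J$, and let $r_U$ be the rank of $\Gamma\cap U$. There is $B\subset\{1,\dots,J\}$ such that the coordinate functions indexed by $B$ are linearly independent on $U$, and $m_B=\#\{i\colon j(i)\in B\}$ satisfies $\kappa^{m_B}\ge\ep^{-2r_U-\eta/3}$.
\item[(d)] The point $x=(x_1,\dots,x_m)$ is not in the image of the map $\iota\colon F^J\to F^m$ given by $\iota(a)=(a_{j(i)})_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
The linear forms vanishing on $U$ have a basis in echelon form
\[
\lambda_j=\sum_{j'\le j}c_{jj'}Y_{j'},\qquad c_{jj}\ne0\qquad(j\notin B),
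\]
for some set $B$, where the $c_{jj'}$ are algebraic integers. The coordinates indexed by $B$ are linearly independent on $U$. The differences of the points $(\lambda_j(\alpha_v))_{j\notin B}$ span $F^{J-\dim U}$ and generate a group of rank $r-r_U$. Since the sets $W_j$ are nested, applying $\lambda_j$ to solutions of types $1,\dots,j$ gives a solution for these new points at every level in $W_j$. The induction hypothesis yields
\[
\sum_{j\notin B}\#W_j\le\bigl(2(r-r_U)+\eta/2\bigr)\Lambda,
\]
and this is trivial for $U=F^J$. The inequality depends only on the pair $(B,r_U)$, which takes finitely many values. By fixing one $U$ for each value, we see that it holds for all $U$ at once when $\ep$ is small. With \eqref{eq:contra}, we get
\[
\sum_{j\in B}\#W_j\ge(2r_U+\eta/2)\Lambda.
\]
This remains true if every $W_j$ with more than $\lceil(2r+1)\Lambda\rceil$ elements is cut down to that size. Take one solution for each remaining type and level, and round the levels up to integers. The rounding changes $C$ by a bounded factor, and it leaves the ratios of levels of one type at least $\kappa$. This proves (a), (b), and (c).

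Suppose that $x=\iota(a)$. Choose a type $j$ occurring at least $m/J$ times, with least level $w$ and greatest level $w'$. As $\Gamma$ spans $F^J$, we have $a_j\ne\alpha_{v,j}$ for some $v\in S_+$. Apply the product formula to $a_j-\alpha_{v,j}$, using \eqref{eq:sol} with level $w'$ at $v$ and with level $w$ elsewhere. We obtain $d_ve_vw'\le w+O(1)$, so $w'\ll w$. But $w'/w\ge\kappa^{m/J-1}$, which tends to infinity as $\ep\to0$. This proves (d).
\end{proof}

We fix these solutions, and we set
\[
\gamma=\frac{\eta\ep}{40J(r+1)},\qquad\tau=1+\ep-2\gamma,\qquad L=\lceil7m\ep/\gamma\rceil\ll m.
\]
Identify $\Gamma$ with $\Z^r$, and fix an integer $R\ge1$ such that every $\alpha_v$ lies in $[-R,R]^r$. For integers $0\le l\le L$, put $\Sigma_l=\iota(\Gamma\cap[-Rl,Rl]^r)$. Then
\begin{equation}\label{eq:box}
\Sigma_l+\iota(\alpha_v)\subset\Sigma_{l+1}\qquad(0\le l<L,\ v\in S_+).
\end{equation}
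We have $1<\tau<\kappa$ and $(\kappa/\tau)^m\le e^{2\gamma m}\le\ep^{-\eta/10}$. Also $RLm=\ep^{-2-o(1)}$. Hence (c) implies
\begin{equation}\label{eq:room}
\kappa^{m_B}(\tau/\kappa)^m>(2RLm+1)^{r_U}.
\end{equation}

\section{Applying Kleiman's criterion}\label{S5}

From now on, the monomial $X^k\in F[X]=F[X_1,\dots,X_m]$ has weight $w\cdot k=\sum_iw_ik_i$. Let $\deg P$ be the largest weight of a monomial in $P$, and let $\ord_aP$ be the least weight of a monomial in $P(a+X)$, with $\ord_a0=\infty$. Write
\begin{gather*}
\ord_lP=\min_{a\in\Sigma_l}\ord_aP,\qquad(TP)(X)=P(X+x),\\
\cP(H)=\{P\colon\deg P\le H\},\qquad\fa_l(D)=\{P\colon\ord_lP\ge D\}.
\end{gather*}
Translations preserve $\deg$, and $\fa_l(D)$ is an ideal containing $\fa_L(D)$. The main result of this section is an interpolation estimate.

\begin{proposition}\label{interp}
There is $c_0\ge0$, independent of $D$, such that
\[
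F[X]=\cP\bigl((1+\ep-\gamma)D+c_0\bigr)+\fa_L(D)\qquad\text{for all }D\ge0.
\]
\end{proposition}

\begin{lemma}\label{adapted}
Given two filtrations of a finite-dimensional vector space, there is a basis such that every member of either filtration is spanned by a subset of the basis. We call such a basis \textup{adapted}.
\end{lemma}

\begin{proof}
See \cite[Lemma~3.2]{CZ}.
\end{proof}

\begin{lemma}\label{curve}
Let $f=(f_1,\dots,f_m)$ be rational functions, not all constant, on a smooth irreducible projective curve $\mathcal C$ over $\overline F$. Let $Y_\infty$ be the set of their poles, and let $Y_0=f^{-1}(\Sigma_L)$. With $\nu_y$ denoting the order at $y\in\mathcal C$, put
\[
p(y)=\max_i\frac{-\nu_y(f_i)}{w_i}\quad(y\in Y_\infty),\qquad z(y)=\min_i\frac{\nu_y(f_i-f_i(y))}{w_i}\quad(y\in Y_0).
\]
Then $Z=\sum_{Y_0}z(y)$ and $\Pi=\sum_{Y_\infty}p(y)$ satisfy $Z\le\tau\Pi$.
\end{lemma}

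\begin{proof}
We may assume that $Y_0\ne\emptyset$. For a function $g\ne0$ regular outside $Y_\infty$, define
\[
\delta(g)=\max_{y\in Y_\infty}\frac{-\nu_y(g)}{p(y)},\qquad\nu(g)=\min_{y\in Y_0}\frac{\nu_y(g)}{z(y)},\qquad\omega(g)=\min_{y\in Y_0}\frac{\nu_y(g-g(y))}{z(y)}.
\]
Since $g$ has as many zeros as poles,
\begin{equation}\label{eq:zeros}
\nu(g)Z\le\delta(g)\Pi.
\end{equation}
Subtract from $f$ one of its values on $Y_0$. Then $f(Y_0)=\iota(\Omega)$, where $\Omega\subset\Gamma$ contains $0$ and lies in a translate of $[-RL,RL]^r$. If $\Omega=\{0\}$, then \eqref{eq:zeros} for a non-constant $f_i$ gives $Z\le\Pi$. Otherwise, let $U$ be the span of $\Omega$, and take $B$ from Proposition~\ref{select}(c).

Let $V$ be the $\overline F$-span of $f_1,\dots,f_m$. Its elements have a common zero, so $V$ contains no non-zero constant. Let $g_1,\dots,g_k$ be a basis of $V$ adapted to the filtrations defined by $\delta$ and $\omega$. The numbers $\delta_s=\delta(g_s)$ and $\omega_s=\omega(g_s)$ are positive and finite.

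For $t>0$, consider the subspaces $\{\delta\le t\}$ and $\{\kappa\omega>t\}$ of $V$. The function $f_i$ lies in the first if $w_i\le t$ and in the second if $t<\kappa w_i$. Hence their sum is $V$, and their intersection contains every $f_i$ with $w_i\le t<\kappa w_i$. These $f_i$ have distinct types by (b). Those with $j(i)\in B$ are linearly independent, as we see by evaluating them on $Y_0$. Counting dimensions, we get
\[
\#\{s\colon\delta_s\le t\}-\#\{s\colon\kappa\omega_s\le t\}\ge\#\{i\colon j(i)\in B,\ w_i\le t<\kappa w_i\}.
\]
Integration against $dt/t$ gives $\prod_s(\kappa\omega_s/\delta_s)\ge\kappa^{m_B}$. As $k\le m$, it follows from \eqref{eq:room} that
\begin{equation}\label{eq:count}
\prod_{s=1}^k\frac{\tau\omega_s}{\delta_s}>(2RLm+1)^{r_U}.
\end{equation}

Let $\mathbf g=(g_1,\dots,g_k)$, and consider the rational map
\[
\Phi\colon\mathcal C^k\dashrightarrow\mathbb A^k,\qquad\Phi(y_1,\dots,y_k)=\mathbf g(y_1)+\dots+\mathbf g(y_k).
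\]
In characteristic zero, the differentials $dg_s$ are linearly independent over $\overline F$. So the Jacobian of $\Phi$ is not identically zero, and $\Phi$ is dominant. The set $\Phi(Y_0^k)$ is a linear image of the $k$-fold sumset of $\Omega$. This sumset lies in a box of side $2RLk$ and in the group $\Gamma\cap U$, on which some projection to $r_U$ coordinates of $\Z^r$ is injective. Hence $\#\Phi(Y_0^k)\le(2RLm+1)^{r_U}$.

As $D\to\infty$, there are $\sim(\tau D)^k/(k!\prod\delta_s)$ monomials of degree at most $\tau D$ for the weights $\delta_s$. Vanishing at a point to order $D$ for the weights $\omega_s$ imposes $\sim D^k/(k!\prod\omega_s)$ conditions. By \eqref{eq:count}, for some $D>0$ there is a polynomial $Q\ne0$ of degree at most $\tau D$ which vanishes to order $D$ on $\Phi(Y_0^k)$. Put $G=Q\circ\Phi\ne0$.

Let $\mathcal R$ be the finite-dimensional space of functions regular outside $Y_\infty$ with $\delta\le\tau D$. Choose a basis $(u_\beta)$ of $\mathcal R$ adapted to $\delta$ and $\nu$. Multiplying out shows that $G\in\mathcal R^{\otimes k}$ and that every tensor $u_{\beta_1}\otimes\dots\otimes u_{\beta_k}$ occurring in $G$ satisfies $\sum_s\delta(u_{\beta_s})\le\tau D$.

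These tensors also satisfy $\sum_s\nu(u_{\beta_s})\ge D$. To see this, give a local parameter $t_y$ at $y\in Y_0$ the weight $1/z(y)$. The Taylor expansion of $G$ at any point of $Y_0^k$ then has no term of weight less than $D$. Because the basis is adapted, the parts of weight $\nu(u_\beta)$ of the expansions of the $u_\beta$ are linearly independent in $\bigoplus_{y\in Y_0}\overline F[t_y]$. So are their tensor products. The tensors with least $\sum_s\nu(u_{\beta_s})$ therefore contribute a non-zero term of that weight, which proves the claim.

Summing \eqref{eq:zeros} over the factors of one tensor occurring in $G$, we obtain $DZ\le\tau D\Pi$.
\end{proof}

\begin{lemma}\label{blowup}
Let $\varphi\colon\mathcal X'\to\mathcal X$ be the blow-up of a non-zero ideal sheaf $\mathcal I$ on an irreducible projective variety, with exceptional divisor $\mathcal E$. For all large $n$ and every Cartier divisor $\mathcal D$ on $\mathcal X$, we have $H^1(\mathcal X,\mathcal I^n(\mathcal D))=H^1(\mathcal X',\mathcal O(\varphi^*\mathcal D-n\mathcal E))$.
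\end{lemma}

\begin{proof}
See \cite[Lemma~5.4.24]{Lazarsfeld}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{interp}]
The assertion concerns the rank of a linear map, so we may work over $\overline F$. Let $w_0$ be a common multiple of the $w_i$. On the weighted projective space $\mathcal X=\mathbb P(1,w_1,\dots,w_m)\supset\mathbb A^m$, the divisor $\mathcal D$ of $X_0^{w_0}$ is Cartier and ample. The sections $X_0^{w_0}$ and $X_i^{w_0/w_i}$ generate $\mathcal O(\mathcal D)$, and $H^0(\mathcal X,\mathcal O(n\mathcal D))=\cP(nw_0)$. Let $\mathcal I$ be the ideal sheaf which is trivial outside $\Sigma_L$ and is generated at $a\in\Sigma_L$ by the $(X_i-a_i)^{w_0/w_i}$. We use the notation of Lemma~\ref{blowup}.

The class $\tau\varphi^*\mathcal D-\mathcal E$ is nef. Indeed, it is positive on curves contracted by $\varphi$ and on curves lying over $\mathcal X\setminus\mathbb A^m$. For any other irreducible curve, apply Lemma~\ref{curve} to the coordinate functions on its normalization. The degrees of $\varphi^*\mathcal D$ and $\mathcal E$ on the curve are $w_0\Pi$ and $w_0Z$, and $Z\le\tau\Pi$.

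Since $s\varphi^*\mathcal D-\mathcal E$ is ample for large $s$, Kleiman's criterion shows that it is ample for every $s>\tau$. Choose positive integers $n_1,n_2$ with $\tau<n_1/n_2\le\tau+\gamma$. Serre vanishing and Lemma~\ref{blowup} give $H^1(\mathcal X,\mathcal I^{nn_2}(nn_1\mathcal D))=0$ for all large $n$. Thus $\cP(nn_1w_0)$ surjects onto the sections of $\mathcal O_{\mathcal X}/\mathcal I^{nn_2}$, and hence onto the quotient by $\fa_L(nn_2w_0)$. It remains to take the least such $n$ with $nn_2w_0\ge D$.
\end{proof}

\begin{corollary}\label{unity}
For all large $D$, there is $\Theta\in\cP(3D)$ such that $\Theta\in\fa_L(D)$ and $1-T\Theta\in\fa_L(D)$.
\end{corollary}

\begin{proof}
Put $D'=(1+\ep)D+c_0$ and $w^*=\max w_i$. Let $\mathfrak b$ be the ideal generated by $\fa_L(D)\cap\cP(D'+w^*)$. A monomial of degree greater than $D'$ is divisible by one whose degree lies in $(D',D'+w^*]$. By Proposition~\ref{interp}, the latter is congruent modulo $\mathfrak b$ to an element of $\cP(D')$. Induction on the degree gives $F[X]=\cP(D')+\mathfrak b$, and hence $\mathfrak b=\fa_L(D)$.

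The zero set of this ideal is $\Sigma_L$, which is disjoint from $\Sigma_L+x$ by Proposition~\ref{select}(d). So some $\Theta_1\in\fa_L(D)\cap\cP(D'+w^*)$ has no zero on $\Sigma_L+x$. Then $T\Theta_1$ is invertible modulo $\fa_L(D)$. By Proposition~\ref{interp}, it has an inverse $T\Theta_2$ with $\Theta_2\in\cP(D')$. Take $\Theta=\Theta_1\Theta_2$.
\end{proof}

\section{Applying Siegel's lemma and the product formula}\label{S6}

The \textit{$l$-slope} of $P\ne0$ is $(1+\ep)\ord_lP-\deg P$. Let $M_l(\mu,H)$ be the span of the polynomials in $\cP(H)$ of $l$-slope at least $\mu$. From the definition and the inequality $\ord_lP\le\deg P$, we have
\begin{gather}
M_l(\mu,H)\,M_l(\mu',H')\subset M_l(\mu+\mu',H+H'),\label{eq:mult}\\
M_l(\mu,H)=0\qquad\text{if }\mu>\ep H.\label{eq:top}
\end{gather}

\begin{lemma}\label{slopes}
Let $(P_\beta)$ be a basis of $\cP(H)$ adapted to $\deg$ and $\ord_l$. Then $M_l(\mu,H)$ is spanned by the $P_\beta$ of $l$-slope at least $\mu$. Moreover, with $c_1=c_0+2$,
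\begin{gather}
M_l(\mu,H)\cap\cP(H')=M_l(\mu,H')\qquad(H'\le H),\label{eq:strict}\\
\fa_l(D)\cap\cP(H)\subset M_l(\gamma D-c_1,H)\qquad(D\ge0).\label{eq:ideal}
\end{gather}
\end{lemma}

\begin{proof}
If $P_\beta$ occurs in $P$, then $\deg P_\beta\le\deg P$ and $\ord_lP_\beta\ge\ord_lP$. This gives the first assertion and \eqref{eq:strict}. It also shows that $P_\beta$ is not congruent modulo $\fa_l(\ord_lP_\beta+1)$ to a polynomial of smaller degree. By Proposition~\ref{interp},
\[
\deg P_\beta\le(1+\ep-\gamma)(\ord_lP_\beta+1)+c_0.
\]
So the $l$-slope of $P_\beta$ is at least $\gamma\ord_lP_\beta-c_1$, and \eqref{eq:ideal} follows.
\end{proof}

We now take $H$ sufficiently large in terms of all the preceding data, including $\ep$, the $w_i$, and $c_0$. Put
\[
\cN=\dim\cP(H),\qquad\Delta=\frac{\gamma H}{24m},\qquad K=\ep^{4+\eta}H.
\]
The elements of $\cP(H)$ have total degree at most $K$. We also have $\cN\sim H^m/(m!\prod w_i)$, so $\cN\le2^K$.

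\begin{proposition}\label{arith}
For $0\le l<L$ and $\mu\in\R$, the space $M_{l+1}(\mu+3\Delta,H)$ has a subspace of codimension at most $\cN/(20L)$ which $T$ maps into $M_l(\mu,H)$.
\end{proposition}

For a subspace $V\subset F^n$, let $h(V)$ be the height of its Pl\"ucker vector, taken with Euclidean norms at the archimedean places. Let $V^\perp$ be its annihilator.

\begin{lemma}\label{siegel}
We have $h(V^\perp)=h(V)$ and $h(V\cap V')\le h(V)+h(V')$. Every basis $(\mathbf b_i)$ of $V$ satisfies $h(V)\le\sum_i(h(\mathbf b_i)+\frac12\log n)$. Some basis satisfies
\[
\sum_ih(\mathbf b_i)\le h(V)+O_F(\dim V).
\]
\end{lemma}

\begin{proof}
See \cite[Sections~2.8 and~2.9]{BG}. The last assertion is the Bombieri--Vaaler form of Siegel's lemma.
\end{proof}

\begin{lemma}\label{liouville}
Let $G\in\cP(H)$ satisfy $G(x)\ne0$ and $(1+\ep)\ord_{\iota(\alpha_v)}G\ge\deg G+\Delta$ for all $v\in S_+$. Then $h(G)\ge\Delta-O(K)$.
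\end{lemma}

\begin{proof}
Expand $G$ at $\iota(\alpha_v)$ for $v\in S_+$, and at $0$ for the other places. By \eqref{eq:sol},
\[
\log|G(x)|_v-\log|G|_v\le\begin{cases}
-e_v(\deg G+\Delta)/(1+\ep)+O(K)&\text{if }v\in S_+,\\
e_v\deg G+O(K)&\text{if }v\in S_-,\\
0&\text{if }v\notin S.
\end{cases}
\]
The product formula and \eqref{eq:ev} give the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{arith}]
Put $H_s=H-s\Delta$ and $s_0=\lceil48\gamma^{-1}\log m\rceil$. Then $H_{s_0}\le H(1-2m^{-1}\log m)$, so
\[
\cN_0:=\dim\cP(H_{s_0})\le2m^{-2}\cN.
\]
For $0\le s<s_0$, define
\begin{align*}
V_s&=\cP(H_s)\cap\fa_{l+1}\left(\frac{H_s+\mu+2\Delta}{1+\ep}\right),\\
V_s'&=\cP(H_{s+1})^\perp\cap\left(\cP(H)\cap\fa_l\left(\frac{H_s+\mu}{1+\ep}\right)\right)^\perp,
\end{align*}
where annihilators are taken in the dual of $\cP(H)$.

A polynomial of $(l+1)$-slope at least $\mu+3\Delta$ and of degree in $(H_{s+1},H_s]$ lies in $V_s$. Next, let $(P_\beta^*)$ be dual to the basis of Lemma~\ref{slopes}. The space $M_l(\mu,H)^\perp$ is spanned by those $P_\beta^*$ for which $P_\beta$ has $l$-slope less than $\mu$. Such a functional lies in $V'_s$ if $\deg P_\beta\in(H_{s+1},H_s]$. Therefore
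\begin{equation}\label{eq:cover}
M_{l+1}(\mu+3\Delta,H)\subset V_*+\sum_sV_s,\qquad M_l(\mu,H)^\perp\subset V_*'+\sum_sV_s',
\end{equation}
where $V_*$ and $V_*'$ have dimension at most $\cN_0$.

Let $P\in V_s$ and $\lambda\in V'_t$, and define the polynomial
\[
G(X)=\lambda\bigl(P(\,\cdot+X)\bigr).
\]
Then $G(x)=\lambda(TP)$. Write $\partial^{[k]}=\partial^k/k!$. The coefficient of $X^k$ in $G$ is $\lambda(\partial^{[k]}P)$, which vanishes if $w\cdot k\ge H_s-H_{t+1}$. The coefficient of $X^k$ in $G(\iota(\alpha_v)+X)$ is the value of $\lambda$ at $(\partial^{[k]}P)(\,\cdot+\iota(\alpha_v))$. By \eqref{eq:box}, the latter polynomial has order at least $\ord_{l+1}P-w\cdot k$ on $\Sigma_l$. So this coefficient vanishes if
\[
(1+\ep)\,w\cdot k\le H_s-H_t+2\Delta=H_s-H_{t+1}+\Delta.
\]
If $G(x)\ne0$, then Lemma~\ref{liouville} applies and gives $h(G)\ge\Delta-O(K)$. On the other hand, each coefficient of $G$ is a bilinear form in $P$ and $\lambda$ with at most $\cN$ terms and integer coefficients at most $2^K$. Hence $h(G)\le h(P)+h(\lambda)+O(K)$. Since $K/\Delta\ll m\ep^{3+\eta}$ is small, we conclude that
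\begin{equation}\label{eq:vanish}
\lambda(TP)=0\qquad\text{if }h(P)\le\Delta/3\text{ and }h(\lambda)\le\Delta/3.
\end{equation}

A Taylor coefficient at a point of $\Sigma_L$, including the origin, is a functional on $\cP(H)$ of height $O(K\log m)$. The space $V_s$ is the annihilator of a span of such functionals, and $V'_s$ is the intersection of two such spans. By Lemma~\ref{siegel}, each of these spaces has a basis whose heights sum to $O(\cN K\log m)$. Call a vector of one of these bases \textit{large} if its height exceeds $\Delta/3$. As heights are non-negative, the total number $\cN_1$ of large vectors satisfies
\[
\cN_1\ll s_0\,\frac{\cN K\log m}{\Delta}\ll\ep^{2+\eta}m(\log m)^2\,\cN.
\]

Consider the $P\in M_{l+1}(\mu+3\Delta,H)$ which lie in the span of the basis vectors of the $V_s$ that are not large, and for which $TP$ is annihilated by $V_*'$ and by the large basis vectors of the $V'_s$. By \eqref{eq:cover}, they form a subspace of codimension at most $2\cN_0+\cN_1$. By \eqref{eq:cover} and \eqref{eq:vanish}, they satisfy $TP\in M_l(\mu,H)$. Finally,
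\[
\frac{L(2\cN_0+\cN_1)}{\cN}\ll\frac1m+\ep^\eta\log^4\frac1\ep,
\]
so the left-hand side is at most $1/20$ for small $\ep$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S7}

Put $D=H/(3m)$ and $H'=H-3D$, and take $\Theta$ from Corollary~\ref{unity}. Since $\gamma D=8\Delta$ and $H$ is large, \eqref{eq:ideal} shows that
\begin{equation}\label{eq:theta}
\Theta,\ 1-T\Theta\in M_l(7\Delta,3D)\qquad(0\le l\le L).
\end{equation}

Let $0\le l<L$, $\mu\in\R$, and $P\in M_{l+1}(\mu,H')$. Then $\Theta P\in M_{l+1}(\mu+7\Delta,H)$ by \eqref{eq:mult}. We apply Proposition~\ref{arith} to both $P$ and $\Theta P$, and we use \eqref{eq:strict}. For all $P$ in a subspace of codimension at most $\cN/(10L)$, we obtain
\[
TP\in M_l(\mu-3\Delta,H'),\qquad T(\Theta P)\in M_l(\mu+4\Delta,H).
\]
For such $P$, it follows from \eqref{eq:mult} and \eqref{eq:theta} that
\[
TP=T(\Theta P)+(1-T\Theta)\,TP\in M_l(\mu+4\Delta,H).
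\]
As $\deg TP\le H'$, we have $TP\in M_l(\mu+4\Delta,H')$ by \eqref{eq:strict}. The map $T$ is injective, so
\[
\dim M_l(\mu+4\Delta,H')\ge\dim M_{l+1}(\mu,H')-\frac{\cN}{10L}.
\]

By \eqref{eq:ideal} with $D=0$, we have $M_L(-c_1,H')=\cP(H')$. Using the last inequality for $l=L-1,\dots,0$, we find that
\[
\dim M_0(4L\Delta-c_1,H')\ge\dim\cP(H')-\cN/10.
\]
The right-hand side is positive for large $H$, because $\dim\cP(H')/\cN\to(1-1/m)^m\ge1/4$. However,
\[
4L\Delta-c_1\ge\tfrac76\ep H-c_1>\ep H,
\]
so the left-hand side is zero by \eqref{eq:top}. Thus \eqref{eq:contra} is impossible, and Theorem~\ref{main} is proved.\qed

\begin{thebibliography}{99}

\bibitem{BBCP} D. H. Bailey, J. M. Borwein, R. E. Crandall, and C. Pomerance, \emph{On the binary expansions of algebraic numbers}, J. Th\'eor. Nombres Bordeaux \textbf{16} (2004), 487--518.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

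\bibitem{Borel} \'E. Borel, \emph{Sur les chiffres d\'ecimaux de $\sqrt2$ et divers probl\`emes de probabilit\'es en cha\^ine}, C. R. Acad. Sci. Paris \textbf{230} (1950), 591--593.

\bibitem{BE} Y. Bugeaud and J.-H. Evertse, \emph{On two notions of complexity of algebraic numbers}, Acta Arith. \textbf{133} (2008), 221--250.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{On integral points on surfaces}, Ann. of Math. (2) \textbf{160} (2004), 705--726.

\bibitem{CEL} S. D. Cutkosky, L. Ein, and R. Lazarsfeld, \emph{Positivity and complexity of ideal sheaves}, Math. Ann. \textbf{321} (2001), 213--234.

\bibitem{Dubickas} A. Dubickas, \emph{Arithmetical properties of powers of algebraic numbers}, Bull. London Math. Soc. \textbf{38} (2006), 70--80.

\bibitem{EV} H. Esnault and E. Viehweg, \emph{Dyson's lemma for polynomials in several variables (and the theorem of Roth)}, Invent. Math. \textbf{78} (1984), 445--490.

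\bibitem{EF} J.-H. Evertse and R. G. Ferretti, \emph{A further improvement of the Quantitative Subspace Theorem}, Ann. of Math. (2) \textbf{177} (2013), 513--590.

\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem{FLP} L. Flatto, J. C. Lagarias, and A. D. Pollington, \emph{On the range of fractional parts $\{\xi(p/q)^n\}$}, Acta Arith. \textbf{70} (1995), 125--147.

\bibitem{GY} X. Gao and C. H. Yip, \emph{On the fractional parts of certain sequences of $\xi\alpha^n$}, arXiv:2408.02972.

\bibitem{KS} Y. Kanado and K. Saito, \emph{Normality of algebraic numbers and the Riemann zeta function}, arXiv preprint, December 2024.

\bibitem{Kaneko} H. Kaneko, \emph{On normal numbers and powers of algebraic numbers}, Integers \textbf{10} (2010), 31--64.

\bibitem{KK} H. Kaneko and M. Kawashima, \emph{The digit exchanges in the rotational beta expansions of algebraic numbers}, arXiv:1902.05349.

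\bibitem{Lazarsfeld} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{Mahler} K. Mahler, \emph{On the fractional parts of the powers of a rational number (II)}, Mathematika \textbf{4} (1957), 122--124.

\bibitem{OpenAI} OpenAI, \emph{The irrationality exponent of $\pi$ is $2$}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Philippon} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383.

\bibitem{Ridout} D. Ridout, \emph{Rational approximations to algebraic numbers}, Mathematika \textbf{4} (1957), 125--131.

\bibitem{Stephan} R. Stephan, \emph{The Evertse--Ferretti interval result for a set of weights, and the exponent $1/2$ in three complexity bounds}, arXiv:2611.16536.

\end{thebibliography}

\end{document}
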